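# The chord conjecture for fillable contact manifolds with a positive loop

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Arnol'd's chord conjecture for every strongly fillable contact manifold that admits a positive loop of contactomorphisms. There is no assumption on the Legendrian or on the filling, and the bound on the length of the chord is sharp. In particular, the conjecture holds for every contact manifold with a periodic Reeb flow. This includes all prequantizations of closed symplectic manifolds and orbifolds, and all Sasakian manifolds. The main step is a lower bound for Lagrangian displacement energy that is unaffected by small holomorphic spheres in the filling.

## 1. Introduction

Throughout, $(Y,\xi)$ is a closed connected cooriented contact manifold of dimension at least 3, and $\alpha$ is a contact form with Reeb flow $\phi_\alpha^t$. The symplectization is $SY=(0,\infty)_r\times Y$, with Liouville form $\lambda=r\alpha$. Legendrians and Lagrangians are closed, embedded and nonempty.

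A Legendrian $K$ has a *chord of length* $\tau>0$ if $\phi_\alpha^\tau(K)\cap K\neq\emptyset$. The chord conjecture [A] for $Y$ asserts that every $K$ has a chord for every $\alpha$.

A smooth loop of contactomorphisms $(\theta_s)_{s\in\mathbb R/\mathbb Z}$ with $\theta_0=\mathrm{id}$ is *positive* if its Hamiltonian, defined by $h_s\circ\theta_s=\alpha(\partial_s\theta_s)$, is positive. The loop need not be contractible. If such a loop exists, $Y$ is called *weakly non-orderable*, and we put
$$\ell_+(\alpha)=\inf_{\theta\text{ positive}}\int_0^1\max_Y h_s\,ds .$$

For a compactly supported Hamiltonian $G$ on a symplectic manifold, let $\|G\|=\int_0^1(\max G_t-\min G_t)\,dt$. The displacement energy $e(L)$ is the infimum of $\|G\|$ over those $G$ with $\phi_G^1(L)\cap L=\emptyset$.

### Previous results

The conjecture is known in the following cases:

- dimension three (Hutchings–Taubes [HT]);
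- boundaries of subcritical Weinstein domains (Mohnke [Mo]), and of Liouville domains with vanishing symplectic cohomology (Zhou [Z]);
- further Liouville-fillable manifolds, including $S^*T^n$ (Broćić–Cant [BC]; see also Guo–Zhou [GZ]).

Our starting point is the work of Shelukhin [S]. He calls $Y$ *of displacement type* if $e(L)\ge\rho$ for every Lagrangian $L\subset SY$ on which the periods of $\lambda$ lie in $\rho\mathbb Z$. He proves the conjecture for weakly non-orderable manifolds of displacement type [S, Theorem 14]. He verifies displacement type for Liouville-fillable manifolds, hypertight manifolds, manifolds with a $\pi_1$-injective aspherical filling, and certain prequantizations.

His main application [S, Theorem 1] is the chord conjecture for prequantizations that are Liouville fillable, or whose base is symplectically aspherical, or monotone with minimal Chern number at least 2. For a general prequantization he treats relatively spin Legendrians. If $\alpha=f\alpha_0$, where $\alpha_0$ is the prequantization form, his chord has length at most $2\max f$.

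He leaves open the removal of the spin condition, the extension to all periodic Reeb flows, and the removal of the factor 2 [S, Remarks 2 and 5]. We settle all three.

### New results

**Theorem A.** *Let $Y$ be strongly fillable and weakly non-orderable. For every contact form $\alpha$, every Legendrian $K\subset Y$ has a chord of length at most $\ell_+(\alpha)$.*

**Corollary.** *Suppose that $Y$ has a contact form $\alpha_0$ with $\phi^1_{\alpha_0}=\mathrm{id}$. The circle action need not be free. For every smooth $f>0$, every Legendrian has an $f\alpha_0$-chord of length at most $\max f$. This bound is attained in every dimension.*

*In particular, the chord conjecture holds for all prequantizations of closed symplectic manifolds and orbifolds, and for all K-contact manifolds, hence all Sasakian manifolds.*

We deduce Theorem A from the next statement. Put $\lambda_{\mathbb C^k}=\frac12\sum(x_i\,dy_i-y_i\,dx_i)$.

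**Theorem B.** *Let $Y$ be strongly fillable, $k\ge0$ and $\rho>0$. If the periods of $\lambda+\lambda_{\mathbb C^k}$ on a Lagrangian $L\subset SY\times\mathbb C^k$ lie in $\rho\mathbb Z$, then $e(L)\geq\rho$.*

Thus every strongly fillable contact manifold is of displacement type. This is the strongly fillable case of [S, Conjecture 11]. Related work of Zhou, using augmentations, is announced in [S, Remark 12].

Theorem B follows from a variant of Chekanov's inequality [C] that allows holomorphic spheres of arbitrarily small area and arbitrary Chern number.

**Theorem C.** *Let $L$ be a Lagrangian in a closed symplectic manifold $(Z,\omega)$, and let $\rho>0$ and $\kappa\geq1$. Suppose there are a compatible almost complex structure $J$ and a closed 2-form $\sigma$ such that:*

1. *$\sigma=\omega$ near $L$;*
2. *$0\le\sigma(v,Jv)\le\kappa\,\omega(v,Jv)$ for all $v\in TZ$;*
3. *the periods of $\sigma$ on $H_2(Z,L;\mathbb Z)$ lie in $\rho\mathbb Z$.*

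*Then $e(L)\ge\rho/\kappa$.*

We do not treat non-fillable manifolds. Theorem B fails for some overtwisted manifolds [Mu], and overtwisted manifolds can carry positive loops [H].

### Method and credits

The sharp constant comes from suspending Mohnke's Lagrangian [Mo] along the positive loop. Lagrangian suspension was used for energy estimates by Polterovich [P], and similar embeddings built from positive loops appear in [EKP].

The proof of Theorem C uses only Hamiltonian Floer theory over $\mathbb F_2$, so no spin condition arises. Modulo high energy, the Floer complex of a Hamiltonian concentrated near $L$ splits off the noncontractible Floer complexes of $T^*L$ studied in [BPS, W]. These produce arbitrarily many long bars, which is impossible if $L$ can be displaced cheaply. The truncation is in the spirit of [Z], and the counting of long bars is in the spirit of [CGG].

Virtual techniques enter only through the Floer complex of Bai and Xu, quoted as Theorem 4.1. For Liouville-fillable $Y$, Theorem B follows directly from [C], so the sharp bound in that case needs no virtual techniques.

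## 2. Theorem B implies Theorem A

**Proposition 2.1.** *Let $Y$ be as in Theorem A. If $L\subset\{r\le1\}\subset SY$ is a Lagrangian on which the periods of $\lambda$ lie in $\rho\mathbb Z$, then $\rho\le\ell_+(\alpha)$.*

*Proof.* Let $\theta_s$ be a positive loop. Let $\Theta_s$ be its lift to $SY$, so that $\Theta_s^*\lambda=\lambda$. The generating vector field $V_s$ of $\Theta_s$ satisfies $\lambda(V_s)=H_s$, where $H_s=rh_s>0$. Differentiating $\Theta_s(\Theta_s^{-1}z)=z$ gives
$$\lambda(\partial_s\Theta_s^{-1}z)=-H_s(z).$$

Define $\Psi:SY\times\mathbb R/\mathbb Z\to SY\times\mathbb C$ by
$$\Psi(z,s)=\Big(\Theta_s^{-1}z,\ \sqrt{H_s(z)/\pi}\;e^{2\pi is}\Big).$$
This is an embedding, because the second coordinate determines $s$ and the first then determines $z$. Moreover,
$$\Psi^*(\lambda+\lambda_{\mathbb C})=(\lambda-H_s\,ds)+H_s\,ds=\lambda .$$
Hence $L'=\Psi(L\times \mathbb R/\mathbb Z)$ is a Lagrangian with periods in $\rho\mathbb Z$. By Theorem B, $e(L')\ge\rho$.

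Let $m(s)>\max_Yh_s$ be a smooth periodic function. Since $r\le1$ on $L$, the projection of $L'$ to $\mathbb C$ lies in the star-shaped disc
$$\{\,b e^{2\pi is}: b\ge 0,\ \pi b^2\le m(s)\,\},$$
which has area $\int_0^1m\,ds$. A disc in the plane can be displaced by a compactly supported Hamiltonian $G$ with $\|G\|$ arbitrarily close to its area.

Multiply $G$ by a compactly supported function $SY\to[0,1]$ that equals 1 near the projection of $L'$ to $SY$. The product displaces $L'$ and has the same norm as $G$. Therefore $\rho\le\int_0^1m\,ds$. Now take the infimum over $m$ and $\theta$. ∎

*Proof of Theorem A.* Suppose that $K$ has no chord of length at most $\tau$. Then
$$j:K\times[0,\tau]\times(0,1]\to SY,\qquad j(x,t,r)=(r,\phi_\alpha^t x),$$
is an embedding with $j^*\lambda=r\,dt$.

Given $0<\rho<\tau$, choose an embedded circle $\gamma\subset(0,\tau)\times(0,1)$ enclosing area $\rho$. Mohnke's Lagrangian $j(K\times\gamma)$ has periods in $\rho\mathbb Z$. Proposition 2.1 gives $\rho\le\ell_+(\alpha)$, and hence $\tau\le\ell_+(\alpha)$.

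So for every $\tau>\ell_+(\alpha)$ there is a chord of length at most $\tau$. The set of chord lengths is closed and bounded away from zero, because $K$ is compact and nowhere tangent to the Reeb field. Its minimum is therefore at most $\ell_+(\alpha)$. ∎

*Proof of the Corollary.* Niederkrüger and Pasquotto [NP] proved that a closed contact manifold whose Reeb flow is a locally free circle action has a smooth strong filling. The Reeb flow of $\alpha_0$ is a positive loop, and its Hamiltonian with respect to $f\alpha_0$ is $f$. So Theorem A applies, with $\ell_+(f\alpha_0)\le\max f$.

On a K-contact manifold, the closure of the Reeb flow is a torus of contactomorphisms. A rational element of its Lie algebra close to the Reeb field generates a positive circle action. This action is the Reeb flow of another contact form for $\xi$, so the previous case applies.

For sharpness, take $Y=S^{2n-1}/\{\pm1\}$ with Reeb flow $[z]\mapsto[e^{\pi it}z]$, and $f=1$. The chord lengths of the real locus $K=\mathbb{RP}^{n-1}$ are exactly the positive integers. ∎

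## 3. Theorem C implies Theorem B

Call a compatible almost complex structure on part of a symplectization *split* if it preserves both the contact distribution and the plane spanned by $\partial_r$ and the Reeb field. For such a $J$, both $(dr\wedge\alpha)(v,Jv)$ and $d\alpha(v,Jv)$ are nonnegative.

For any $\kappa>1$ and $r_1>0$ there is a smooth function $\zeta$ on $[0,\infty)$ with
$$\zeta=0\text{ near }0,\qquad \zeta(r)=r\text{ for }r\ge r_1,\qquad 0\le\zeta'\le\kappa .$$
We call it a *$\kappa$-cutoff at $r_1$*. It satisfies $0\le\zeta\le\kappa r$. Since $d(\zeta\alpha)=\zeta'\,dr\wedge\alpha+\zeta\,d\alpha$, every split $J$ satisfies
$$0\le d(\zeta\alpha)(v,Jv)\le\kappa\, d(r\alpha)(v,Jv).\tag{1}$$

*Proof of Theorem B.* Let $G$ displace $L$, and fix $\kappa>1$. Choose $0<r_-<r_+$ and a closed disc $D\subset\mathbb C$ such that $L$ and the support of $G$ lie in the interior of $[r_-,r_+]\times Y\times D^k$. Let $\zeta$ be a $\kappa$-cutoff at $r_-$, and choose $\varepsilon>0$ with $\zeta=0$ on $[0,2\varepsilon]$.

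*The filling.* Take a strong filling $W$. After attaching a piece of $SY$ and rescaling the symplectic form, we may assume that a collar of $\partial W$ is $((\varepsilon',\varepsilon]\times Y,d(r\alpha))$.

*The cap.* By Conway–Etnyre [CE] and Lazarev [L], every closed cooriented contact manifold is the strongly concave boundary of a compact symplectic manifold. Let $(C,\omega_C)$ be such a cap for $Y$. As above, we may assume that it has a collar $([1,1+\varepsilon'')\times Y,d(r\alpha))$.

Let $b(r)$ be supported in this collar and equal to 1 near $\partial C$. The form
$$\mu=\omega_C-d(b\,r\alpha)$$
is closed and vanishes near $\partial C$. After adding to $\omega_C$ a small closed form supported in the interior, we may assume that $[\mu]\in H^2(C,\partial C;\mathbb R)$ is rational. Choose $M>r_+$ so that the periods of $M\mu$ on $H_2(C,\partial C;\mathbb Z)$ lie in $\rho\mathbb Z$.

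*The closed manifold.* Form
$$X=W\ \cup\ \big([\varepsilon,M]\times Y,\,d(r\alpha)\big)\ \cup\ (C,M\omega_C).$$
Define a closed form $\sigma_X$ to be $0$ on $W$, $d(\zeta\alpha)$ on the neck, and $M\omega_C$ on $C$. Choose a compatible $J_X$ that is split on the neck. By (1),
$$0\le\sigma_X(v,J_Xv)\le\kappa\,\omega_X(v,J_Xv).$$
Also $\sigma_X=d\vartheta+M\mu$, where $\vartheta$ is a global 1-form equal to $\lambda$ on $[r_-,r_+]\times Y$.

Embed $D$ symplectically in a sphere $S^2$ whose area lies in $\rho\mathbb Z$. Write $\omega_{S^2}=d\vartheta'+\mu'$, where $\vartheta'=\lambda_{\mathbb C}$ and $\mu'=0$ on $D$. The periods of $\mu'$ on $H_2(S^2,D;\mathbb Z)=\mathbb Z[S^2]$ lie in $\rho\mathbb Z$.

Let $Z=X\times(S^2)^k$, with the product almost complex structure and $\sigma=\sigma_X\oplus\omega_{S^2}^{\oplus k}$. Conditions 1 and 2 of Theorem C hold. By Stokes' theorem, every $A\in H_2(Z,L;\mathbb Z)$ satisfies
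$$\int_A\sigma\ \in\ \int_{\partial A}(\lambda+\lambda_{\mathbb C^k})+\rho\mathbb Z=\rho\mathbb Z,$$
which is condition 3.

Extend $G$ by zero to $Z$. Theorem C gives $\|G\|\ge\rho/\kappa$. Let $\kappa\to1$. ∎

## 4. Floer-theoretic input

We use the convention $\omega(X_H,\cdot)=dH$. A *Floer cylinder* is a map $u$ from $\mathbb R\times S^1$ solving
$$\partial_su+J(\partial_tu-X_{H_t}(u))=0 .$$
Its energy is $E(u)=\int|\partial_su|^2$. It is *regular* if its linearized operator is surjective.

Put
$$\Lambda=\Big\{\sum_i n_iT^{E_i}: n_i\in\mathbb F_2,\ 0\le E_i\to\infty\Big\},\qquad \Lambda_a=\Lambda/T^a\Lambda .$$
The ring $\Lambda$ is a valuation ring with residue field $\mathbb F_2$. In particular, a finitely generated submodule of $\Lambda^\nu$ is free of rank at most $\nu$.

### 4.1. Closed manifolds

Let $(Z,\omega)$ be closed, $J$ compatible, and $H$ a nondegenerate 1-periodic Hamiltonian. Let $\overline{\mathcal M}(x,y,E)$ be the space of stable broken Floer trajectories from $x$ to $y$, with sphere bubbles allowed, of total index one and total energy $E$, modulo translation.

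**Theorem 4.1** (Bai–Xu). *After auxiliary choices, the free $\Lambda$-module $C(H)$ on the contractible 1-periodic orbits of $H$ carries a differential*
$$\partial x=\sum_{y,E} n(x,y,E)\,T^Ey,\qquad n(x,y,E)\in\mathbb F_2,$$
*with the following properties.*

**(F1)** *If $\overline{\mathcal M}(x,y,E)$ is empty, or consists only of regular unbroken cylinders without bubbles, then $n(x,y,E)$ is its cardinality modulo 2.*

**(F2)** *If $H_0,H_1$ are nondegenerate and $c=\|H_0-H_1\|$, there are $\Lambda$-linear chain maps $C(H_0)\to C(H_1)\to C(H_0)$ whose composition is chain homotopic over $\Lambda$ to $T^c$ times an automorphism.*

This is the mod 2 reduction, weighted by energy, of the integral Floer complex and continuation maps of [BX2, Theorems A and B], which build on [BX1]. See also [BSWX] for the quantitative theory.

We recall how this formulation is read off from the construction. The coefficients count the zeros with trivial isotropy of a perturbed Kuranishi section. In the situation of (F1), the zero set is already finite, transverse and free of isotropy, so the count is the classical one. In (F2), one multiplies the two continuation maps of the linear homotopies by $T^{c_+}$ and $T^{c_-}$, where $c_\pm=\int_0^1\max\big(\pm(H_0-H_1)\big)\,dt$. The usual energy identity shows that these maps, and the homotopy to the continuation map of the constant homotopy, then have nonnegative exponents. Finally $c_++c_-=c$.

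### 4.2. Cotangent bundles

Let $(L,g)$ be a closed connected Riemannian manifold, not necessarily orientable. Give $T^*L$ the form $d\lambda_0$, where $\lambda_0=-p\,dq$, and the compatible almost complex structure $J_g$ induced by the metric. Put $N_R=\{|p|\le R\}$.

The complement of the zero section is a symplectization with $r=|p|$. On it $J_g$ is split. Indeed, $J_g$ exchanges horizontal and vertical components up to sign, and the contact distribution consists of the vectors whose two components are orthogonal to $p$.

Fix a nontrivial free homotopy class $\beta$ of loops in $L$, and let $d_\beta>0$ be the least length of a loop in $\beta$. For $H$ constant at infinity, let $HF^{(b,\infty)}(H;\beta)$ be the Floer homology over $\mathbb F_2$ of the quotient complex of orbits in class $\beta$ whose action $\mathcal A_H=\int p\,dq-H\,dt$ exceeds $b$.

We use the following standard facts from [W, §2].

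- If $H$ is supported in $\operatorname{int}N_R$, then cylinders connecting orbits in class $\beta$ stay in $N_R$.
- If $H_0\le H_1$, there is a monotone map $HF^{(b,\infty)}(H_0;\beta)\to HF^{(b,\infty)}(H_1;\beta)$. These maps are functorial.
- A monotone map is an isomorphism if $b$ avoids the action spectrum in class $\beta$ along a monotone homotopy.

**Theorem 4.2** (Weber). *Let $H_0\le H_1$ be compactly supported in $S^1\times\operatorname{int}N_R$, with $H_1\le-S$ on the zero section. For generic $b\in(Rd_\beta,S)$, the monotone map*
$$HF^{(b,\infty)}(H_0;\beta)\to HF^{(b,\infty)}(H_1;\beta)$$
*is nonzero.*

Indeed, let $\mathcal L_\beta L$ be the free loop space component of $\beta$. By [W, §3 and Figure 1], after rescaling the metric, the map on $\mathbb F_2$-homology induced by the inclusion of a nonempty energy sublevel set into $\mathcal L_\beta L$ factors through this monotone map.

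Call $H$ *$\beta$-regular* if its orbits in class $\beta$ are nondegenerate and all cylinders between them are regular. In that case, let $C_\beta(H)$ be the free $\Lambda$-module on these orbits, with the differential that counts index one cylinders $u$ with weight $T^{E(u)}$.

**Lemma 4.3.** *Given $\beta$ and $a>0$, there is $S_\beta>0$ with the following property. If $H$ is $\beta$-regular, supported in $S^1\times\operatorname{int}N_3$, and at most $-S_\beta$ on the zero section, then the homology of $C_\beta(H)\otimes\Lambda_a$ contains a submodule isomorphic to $\Lambda_a$.*

*Proof.* Choose $R>3+a/d_\beta$. Choose a function $\chi(|p|)$ with values in $[0,1]$ that equals 1 on $N_3$, is supported in $\operatorname{int}N_R$, and satisfies $a|\chi'|<d_\beta$. Put $S_\beta=Rd_\beta+1$, and take a generic $b\in(Rd_\beta,S_\beta)$. Consider the monotone maps
$$HF^{(b,\infty)}(H-a;\beta)\to HF^{(b,\infty)}(H-a\chi;\beta)\to HF^{(b,\infty)}(H;\beta).$$
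The second is nonzero by Theorem 4.2.

Along the linear homotopy from $H-a$ to $H-a\chi$, the Hamiltonian does not change on $N_3$. Outside $N_3$ it is radial, with slope less than $d_\beta$ in absolute value, so it has no orbits in class $\beta$ there. The first map is therefore an isomorphism.

Since $\mathcal A_{H-a}=\mathcal A_H+a$, the composition is the natural map
$$HF^{(b-a,\infty)}(H;\beta)\to HF^{(b,\infty)}(H;\beta),\tag{2}$$
so this map is nonzero.

After a filtration-preserving change of basis, a finite filtered complex over a field is a direct sum of single cycles and pairs $\partial x=y$. Since (2) is nonzero, there is either a single cycle or a pair with $\mathcal A_H(x)-\mathcal A_H(y)\geq a$. Energy equals action difference. Hence $C_\beta(H)$ has a direct summand that is either $\Lambda$ with zero differential or $\Lambda\xrightarrow{T^E}\Lambda$ with $E\ge a$. In both cases the differential of this summand vanishes modulo $T^a$. ∎

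## 5. Proof of Theorem C

Passing to a component, we may assume that $L$ is connected. Suppose that $G$ displaces $L$ and $\|G\|<\rho/\kappa$. Increasing $\kappa$ slightly, we may assume that $\kappa>1$.

### Step 1. Choices

Replace $(Z,L,\sigma)$ by
$$(Z\times S^2,\ L\times S^1,\ \sigma\oplus\omega_{S^2}),$$
where the equator $S^1$ divides $S^2$ into two discs of area $\rho$. Conditions 1–3 still hold, and the pullback of $G$ displaces the new Lagrangian with the same norm. We keep the notation $Z,L,\sigma,G$. The iterates of the equator give distinct nontrivial free homotopy classes $\beta_1,\beta_2,\dots$ in $L$, all contractible in $Z$.

Perturb $G$ to be nondegenerate, and reparametrize time so that $G_t=0$ for $t$ near $0$ and $1$. Let $\nu$ be the number of fixed points of $\phi_G^1$, and put $m=\nu+1$. Fix $a$ with
$$\|G\|<a<\rho/\kappa .$$

Choose a Weinstein neighbourhood of $L$ on which $\sigma=\omega$. Scale the metric on $L$ so that this neighbourhood contains $N_4$. Modify $J$ inside $N_4$ so that $J=J_g$ near $N_3$. Condition 2 is unaffected, because $\sigma=\omega$ there.

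Let $\zeta$ be a $\kappa$-cutoff at 1. Define a closed 2-form on $Z$ by
$$\eta=d\Big(\frac{\zeta(|p|)}{|p|}\lambda_0\Big)\ \text{ on }N_3,\qquad \eta=\sigma\ \text{ outside }N_1 .$$
Choose $\delta\in(0,1)$ so small that $\zeta=0$ on $[0,\delta]$ and $\phi_G^1(N_\delta)\cap N_\delta=\emptyset$. Then:

- **(η1)** $\eta=0$ on $N_\delta$, and $\eta=\omega$ on $N_3\setminus N_1$.
- **(η2)** $0\le\eta(v,Jv)\le\kappa\,\omega(v,Jv)$ everywhere.
- **(η3)** The periods of $\eta$ on $H_2(Z,N_\delta;\mathbb Z)\cong H_2(Z,L;\mathbb Z)$ lie in $\rho\mathbb Z$.

Property (η2) follows from (1) and condition 2. Property (η3) holds because $\eta-\sigma$ has a global primitive that vanishes on $L$.

Finally, fix an autonomous Hamiltonian $F$ supported in $\operatorname{int}N_\delta$ with
$$F|_L<-\max_{j\le m}S_{\beta_j},$$
where the constants come from Lemma 4.3.

### Step 2. Confinement of low-energy cylinders

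Call a loop *essential* if it lies in $N_3$ and is not contractible in $N_3$.

**Lemma 5.1.**

(a) *No nonconstant $J$-holomorphic sphere of area at most $a$ meets $N_2$.*

*Moreover, $F$ has an open neighbourhood $\mathcal U\subset C^\infty(S^1\times Z)$ such that the following hold for all $H\in\mathcal U$.*

(b) *Every essential 1-periodic orbit of $H$ lies in $\operatorname{int}N_1$.*

(c) *Let $u$ be a Floer cylinder of $H$ with $E(u)\le a$. If some loop $u(s,\cdot)$ is essential and lies in $\operatorname{int}N_2$, then all of $u$ lies in $\operatorname{int}N_2$.*

*Proof.* (a) Let $v$ be a nonconstant sphere meeting $N_2$. Since $\omega$ is exact on $N_3$, the sphere leaves $N_3$. By (η1) and (η2), $\int v^*\eta>0$. By (η3), $\int v^*\eta\ge\rho$. So the area of $v$ is at least $\rho/\kappa>a$.

(b) Essential orbits of Hamiltonians $H_i\to F$ subconverge to an essential orbit of $F$. This orbit is nonconstant, so it lies in $\operatorname{supp}F\subset\operatorname{int}N_1$.

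(c) Suppose that there are $H_i\to F$ and cylinders $u_i$ violating the claim. Starting from the given loop, move in the $s$-direction until the loop first touches $\partial N_2$. After translating, we may assume that $u_i(0,\cdot)$ is essential, lies in $N_2$, and meets $\partial N_2$.

Apply Gromov compactness on compact subsets of the cylinder [MS, Chapters 4 and 5]. A subsequence converges in $C^\infty_{\rm loc}$, away from a finite set $\Gamma$, to a smooth Floer cylinder $u$ of $F$ with $E(u)\le a$. For each $z\in\Gamma$, a nonconstant sphere of area at most $a$ passes through $u(z)$.

By continuity, $u(0,\cdot)\subset N_2$. So (a) shows that $\Gamma$ misses $\{0\}\times S^1$. Hence $u(0,\cdot)$ is essential, and $u(z_0)\in\partial N_2$ for some $z_0\in\{0\}\times S^1$.

The map $u$ is $J$-holomorphic on $u^{-1}(Z\setminus N_\delta)$, and $u^*\eta=0$ elsewhere. Thus $u^*\eta$ is pointwise nonnegative, and
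$$0\le\int u^*\eta\le\kappa E(u)<\rho.\tag{3}$$

Since $E(u)<\infty$, there are sequences $s_i^\pm\to\pm\infty$ along which $\|\partial_su(s_i^\pm,\cdot)\|_{L^2}\to0$. After passing to subsequences, the loops $u(s_i^\pm,\cdot)$ converge in $W^{1,2}$ to 1-periodic orbits $x^\pm$ of $F$. At each end there are two cases.

- If $x^\pm$ lies in $\operatorname{supp}F$, the loops eventually lie in $N_\delta$.
- Otherwise $x^\pm$ is constant, and the loops bound discs whose $\eta$-areas tend to zero.

Add these discs to $u|_{[s_i^-,s_i^+]\times S^1}$ where they occur. The result is a relative cycle in $(Z,N_\delta)$. By (η3), and letting $i\to\infty$, we get $\int u^*\eta\in\rho\mathbb Z$. Together with (3), this gives $u^*\eta\equiv0$.

Near $u(z_0)$ we have $\eta=\omega$, so $u$ is constant near $z_0$. By unique continuation, $u$ is constant on the component $O$ of $u^{-1}(Z\setminus N_\delta)$ containing $z_0$. It takes the same value on $\overline O$, so $\overline O=O$. Hence $O$ is the whole cylinder and $u$ is constant. This contradicts the fact that $u(0,\cdot)$ is essential. ∎

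### Step 3. Splitting the Floer complex

Shrink $\mathcal U$ so that every $H\in\mathcal U$ satisfies
$$\|H-F\|<a-\|G\|,\qquad H|_{S^1\times L}<-\max_{j\le m} S_{\beta_j}.$$

Choose $H'\in\mathcal U$, supported in $S^1\times\operatorname{int}N_3$, such that all its 1-periodic orbits meeting $N_2$ are nondegenerate. To obtain one, cut off a close nondegenerate approximation of $F$ outside $N_{5/2}$. This nondegeneracy condition is open. After a further small perturbation ([FHS, Theorem 5.1], [W, §2.1]), we may assume that $H'$, viewed on $T^*L$, is $\beta_j$-regular for all $j\le m$.

The degenerate orbits of $H'$ in $Z$ form a compact set disjoint from $N_2$. A small perturbation near this set gives a nondegenerate $H\in\mathcal U$ with $H=H'$ near $N_2$.

Let $\mathcal P_j$ be the set of essential orbits of $H$ in class $\beta_j$. By Lemma 5.1(b), it is also the set of generators of $C_{\beta_j}(H')$. Its elements are contractible in $Z$, so they are generators of $C(H)$.

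**Lemma 5.2.** *The complex $\bigoplus_{j=1}^m C_{\beta_j}(H')\otimes\Lambda_a$ is a direct summand of $C(H)\otimes\Lambda_a$.*

*Proof.* Consider an element of $\overline{\mathcal M}(x,y,E)$ with $E<a$, where at least one of $x,y$ lies in $\mathcal P_j$.

By Lemma 5.1(b) and (c), the cylinder adjacent to that end lies in $\operatorname{int}N_2$. Its other asymptotic orbit therefore belongs to $\mathcal P_j$. No bubble tree is attached to it. Indeed, a stable bubble tree contains a nonconstant sphere through its attaching point, and Lemma 5.1(a) excludes this.

Continuing along the broken trajectory, we find that $x,y\in\mathcal P_j$ and that every component is a cylinder of $H'$ in class $\beta_j$. By stability, none of these cylinders is independent of $s$. They are regular, so each has index at least one. Hence there is exactly one component.

Conversely, take a cylinder of $H'$ in $T^*L$ that connects orbits in class $\beta_j$ and has energy less than $a$. It lies in $N_3$, so it can be viewed in $Z$. By Lemma 5.1(c) applied to $H'$, it lies in $\operatorname{int}N_2$. It is therefore a cylinder of $H$.

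Now apply (F1). Modulo $T^a$, the differential of $C(H)$ has no entries between $\mathcal P_j$ and its complement, in either direction. Its entries within $\mathcal P_j$ are those of $C_{\beta_j}(H')$. ∎

Let $V$ be the homology of $C(H)\otimes\Lambda_a$. By Lemmas 4.3 and 5.2,
$$V\ \text{ contains a submodule isomorphic to }\ \Lambda_a^{\,m}.\tag{4}$$

### Step 4. Displacement

The 1-periodic Hamiltonian
$$\widetilde G_t=F+G_t\circ\phi_F^{-t}$$
generates $\phi_F^t\phi_G^t$. The map $\phi_F^1$ is supported in $N_\delta$, and $\phi_G^1$ displaces $N_\delta$. So $\phi_F^1\phi_G^1$ has the same fixed points as $\phi_G^1$, and the two maps agree near these points. Hence $\widetilde G$ is nondegenerate and $C(\widetilde G)$ has rank at most $\nu$. Moreover,
$$c:=\|H-\widetilde G\|\le\|H-F\|+\|G\|<a .$$

By (F2), $T^cV$ lies in the image of the homology of $C(\widetilde G)\otimes\Lambda_a$. That homology is a subquotient of $\Lambda^\nu$. Therefore every finitely generated submodule of $T^cV$ is a quotient of a finitely generated submodule of $\Lambda^\nu$, and can be generated by $\nu$ elements.

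On the other hand, by (4), $T^cV$ contains $(T^c\Lambda_a)^m\cong\Lambda_{a-c}^{\,m}$. Since $a-c>0$, this module surjects onto $\mathbb F_2^m$. It therefore needs at least $m=\nu+1$ generators.

This contradiction proves Theorem C, and with it Theorems B and A. ∎

## References

[A] V. I. Arnol'd, First steps in symplectic topology, *Russian Math. Surveys* 41 (1986).

[BC] F. Broćić, D. Cant, Lengths of Reeb chords and Viterbo restriction, arXiv:2606.16270.

[BPS] P. Biran, L. Polterovich, D. Salamon, Propagation in Hamiltonian dynamics and relative symplectic homology, *Duke Math. J.* 119 (2003).

[BSWX] S. Bai, E. Shelukhin, N. Wilkins, G. Xu, Quantum Steenrod powers and Hamiltonian maps, arXiv:2607.25960.

[BX1] S. Bai, G. Xu, Arnold conjecture over integers, arXiv:2209.08599.

[BX2] S. Bai, G. Xu, Integral Hamiltonian Floer theory: Foundations, arXiv:2606.15847.

[C] Yu. Chekanov, Lagrangian intersections, symplectic energy, and areas of holomorphic curves, *Duke Math. J.* 95 (1998).

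[CE] J. Conway, J. Etnyre, Contact surgery and symplectic caps, *Bull. Lond. Math. Soc.* 52 (2020).

[CGG] E. Çineli, V. Ginzburg, B. Gürel, Topological entropy of Hamiltonian diffeomorphisms: a persistence homology and Floer theory perspective, *Math. Z.* 308 (2024).

[EKP] Y. Eliashberg, S. S. Kim, L. Polterovich, Geometry of contact transformations and domains: orderability versus squeezing, *Geom. Topol.* 10 (2006).

[FHS] A. Floer, H. Hofer, D. Salamon, Transversality in elliptic Morse theory for the symplectic action, *Duke Math. J.* 80 (1995).

[GZ] K. Guo, Z. Zhou, The Arnol'd chord conjecture for $ST^*T^3$, arXiv:2606.15318.

[H] J. Hedicke, A non-orderable overtwisted contact structure on the sphere, arXiv:2608.12102.

[HT] M. Hutchings, C. H. Taubes, Proof of the Arnold chord conjecture in three dimensions, I, *Math. Res. Lett.* 18 (2011); II, *Geom. Topol.* 17 (2013).

[L] O. Lazarev, Maximal contact and symplectic structures, *J. Topol.* 13 (2020).

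[Mo] K. Mohnke, Holomorphic disks and the chord conjecture, *Ann. of Math.* 154 (2001).

[MS] D. McDuff, D. Salamon, *J-holomorphic curves and symplectic topology*, 2nd ed., AMS, 2012.

[Mu] E. Murphy, Closed exact Lagrangians in the symplectization of contact overtwisted disks, arXiv:1304.6620.

[NP] K. Niederkrüger, F. Pasquotto, Resolution of symplectic cyclic orbifold singularities, *J. Symplectic Geom.* 7 (2009).

[P] L. Polterovich, Symplectic displacement energy for Lagrangian submanifolds, *Ergodic Theory Dynam. Systems* 13 (1993).

[S] E. Shelukhin, On orderability and the chord conjecture, arXiv:2608.10493.

[W] J. Weber, Noncontractible periodic orbits in cotangent bundles and Floer homology, *Duke Math. J.* 133 (2006); arXiv:math/0410609.

[Z] Z. Zhou, On the minimal symplectic area of Lagrangians, *J. Symplectic Geom.* 20 (2022).
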